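\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[all]{xy}
\usepackage{hyperref}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\cofib}{cofib}
\DeclareMathOperator{\fib}{fib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\bbK}{\mathbb{K}}
\newcommand{\bbS}{\mathbb{S}}
\newcommand{\bbJ}{\mathbb{J}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\mcP}{\mathcal{P}}
\newcommand{\mcR}{\mathcal{R}}
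\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\rprod}{{\textstyle\prod}'}
\newcommand{\leqs}{\leqslant}
\newcommand{\geqs}{\geqslant}

\begin{document}

\title[Lipschitz paths and localizing invariants]{Lipschitz paths and the integral Novikov conjecture for localizing invariants and arbitrary families}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the assembly map of a discrete group, relative to any family of subgroups, is split injective whenever the classifying space of the family has a finite-dimensional model. This holds for every finitary localizing invariant and for coefficients in any stable $\infty$--category with a group action. It extends a theorem of Ramras, Tessera, and Yu, which concerns the $K$--theory of rings, the trivial family, and geometrically finite groups with finite decomposition complexity. In particular, the assembly map in Waldhausen's $A$--theory splits for every finite-dimensional aspherical complex. The proof rests on a decomposition of the space of Lipschitz paths in a graph of bounded degree.
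\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Integral injectivity theorems for assembly maps usually require the group $\Gamma$ to be simple to take apart on the large scale. For groups with a finite classifying space, Bartels~\cite{Bartels} and Carlsson--Goldfarb~\cite{CG} showed that Loday's map
\begin{equation}\label{loday}
H_*(B\Gamma;\bbK(R))\longrightarrow K_*(R[\Gamma])
\end{equation}
is split injective if $\Gamma$ has finite asymptotic dimension. Ramras, Tessera, and Yu~\cite[Theorem 1.1]{RTY} weakened this hypothesis to finite decomposition complexity (FDC), a notion due to Guentner, Tessera, and Yu~\cite{GTY}. In this article we decompose the space of paths in $\Gamma$ instead of $\Gamma$ itself. This turns out to be possible for every group.

The theorem of~\cite{RTY} has been extended several times. Kasprowski~\cite{Kas} treated the family of finite subgroups, assuming that its classifying space is finite-dimensional and that the quotients of $\Gamma$ by its finite subgroups have FDC uniformly. The argument was axiomatized in~\cite{BEKW}, and carried over to $A$--theory in~\cite{BKW-A} and to the $K$--theory of left-exact $\infty$--categories in~\cite{BCKW}. These proofs use both decomposition complexity and the fact that $K$--theory commutes with infinite products. For general localizing invariants, Bunke, Kasprowski, and Winges~\cite{BKW} proved the Farrell--Jones conjecture for hyperbolic groups, CAT(0) groups, and several other classes. Recently Bunke and D\"unzinger~\cite{BD} constructed motivic Dirac and dual Dirac maps for a group acting on a tree, relative to the family of subgroups fixing a vertex.

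To state our result, call a small idempotent complete stable $\infty$--category with a $\Gamma$--action a \emph{$\Gamma$--category}. A \emph{finitary localizing invariant} is a functor $\bbE$ from small idempotent complete stable $\infty$--categories to a presentable stable $\infty$--category $\M$ that preserves filtered colimits and takes exact sequences to cofiber sequences~\cite{BGT}. Non-connective $K$--theory $\bbK$ is the basic example. A $\Gamma$--category $\C$ determines a $\Gamma$--homology theory $H^\Gamma(-;\bbE_\C)$ whose value on $\Gamma/H$ is $\bbE(\C_{hH})$, where $\C_{hH}=\colim_{BH}\C$; see~\cite{DL} and~\cite[Section 2.1]{BKW}. For each family $\F$ of subgroups we obtain an assembly map
\begin{equation}\label{asm}
H^\Gamma(E_\F\Gamma;\bbE_\C)\longrightarrow \bbE(\C_{h\Gamma}).
\end{equation}
The following theorem is proven in Section~\ref{assembly-sec}.

\begin{theorem}\label{main}
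Let $\Gamma$ be a group, and let $\F$ be a family of subgroups such that $E_\F\Gamma$ has a finite-dimensional $\Gamma$--CW model. Then for every finitary localizing invariant $\bbE$ and every $\Gamma$--category $\C$, the assembly map~\eqref{asm} has a left inverse, which is natural in $\C$.
\end{theorem}

The groups in $\F$ may be infinite, and nothing is assumed about their own assembly maps. The theorem applies in particular to the universal invariant, so the splitting exists already for localizing motives. We record some special cases.

\begin{corollary}\label{cor}
\mbox{}
\begin{enumerate}
\item Suppose that $\Gamma$ acts by cellular isometries on a \textup{CAT(0)} polyhedral complex with finitely many isometry types of cells, and let $\F$ be the family of subgroups with a fixed point. Then~\eqref{asm} is split injective for all $\bbE$ and $\C$.
\item For every finite-dimensional aspherical CW complex $B$, the assembly map $B_+\wedge A(*)\to A(B)$ in non-connective $A$--theory is split injective.
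\item If $B\Gamma$ has a finite-dimensional model, then~\eqref{loday} is split injective for every ring or ring spectrum $R$.
\end{enumerate}
\end{corollary}

Part (3) contains~\cite[Theorem 1.1]{RTY}, with the FDC hypothesis removed.

The dimension hypothesis cannot be deleted from Theorem~\ref{main}. For instance, let $C_2$ act on $\mathbb F_4$ as the Galois group, and let $\F$ be trivial. Then $\pi_1$ of the source of~\eqref{asm} surjects onto $H_1(C_2;\bbZ)=\bbZ/2$, while $\pi_1$ of the target is $K_1(M_2(\mathbb F_2))=0$. For the family of finite subgroups one expects the hypothesis to be unnecessary. We have not been able to prove this, so groups such as Thompson's group $F$ are not covered. The hypothesis enters only in the last step, however, and our main technical result is free of it. Here $\Sp^\omega$ denotes the category of finite spectra.

\begin{theorem}\label{iso}
Let $\Gamma$ be any group, $\F$ any family of subgroups, and $T$ a $\Gamma$--set with stabilizers in $\F$. For every $\bbE$ and $\C$, the assembly map~\eqref{asm} is an equivalence for the coefficients $\C\otimes\prod_T\Sp^\omega$, and also for the coefficients $\prod_T\C$.
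\end{theorem}

This theorem plays the role that the bounded Borel conjecture plays in~\cite{RTY}. Its proof has three parts. First, we transfer the problem to the space of all $1$--Lipschitz paths in a Rips complex of $\Gamma$. After the transfer, everything is arbitrarily well controlled except along the flow that shifts the parameter of a path. Second, we assign to each path a fuzzy set of nearby vertices, so that an orbit segment of length $L$ uses at most $\delta L$ vertices, with $\delta$ as small as we like. The assignment is random. It succeeds because averaged distance functions cannot tell a continuous path from a suitable discrete one, and there are only exponentially many discrete paths. Third, this sparseness lets us cut all the moving paths at widely spaced times. The remaining paths stay in a ball for a long time, and they behave like a finite-dimensional space. Two Mayer--Vietoris arguments finish the proof.

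Many of the ingredients come from earlier work. Transfer to a flow space and foliated control are due to Farrell and Jones~\cite{FJ}, and our path space is modeled on the space of generalized geodesics of Bartels and L\"uck~\cite{BL}. The controlled categories are a variant of those in~\cite{BCKW}, and we detect vanishing in reduced products as in~\cite{BKW}. Treating a whole sequence of decompositions at once is the method of~\cite{RTY}. Section~\ref{sparse-sec} combines the exponential shifts of Miller, Peng, and Xu~\cite{MPX}, averaged distance functions as in the barycenter method~\cite{BCG}, Maurey's sampling argument~\cite{Pisier}, and the Lov\'asz local lemma. Markers are a standard tool in dynamics~\cite{Lind}. The final step is a form of Carlsson--Pedersen descent~\cite{CP}, phrased in terms of nilpotence as in~\cite{MNN}. Another consequence of the Farrell--Jones conjecture, the Bass trace conjecture, was recently proven for all groups in~\cite{OAI}; we do not use that result.

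\vspace{.2in}
\noindent{\bf Organization:} Section~\ref{objects} defines the controlled categories, and Section~\ref{MV-sec} proves a Mayer--Vietoris theorem for them. Sections~\ref{sparse-sec} and~\ref{decomp-sec} contain the geometry of Lipschitz paths and can be read on their own. Section~\ref{vanishing-sec} establishes a vanishing theorem for the path space. The transfer is constructed in the final section, where the results above are deduced.

\section{Controlled objects}\label{objects}

All stable categories will be $\infty$--categories, and we complete them under idempotents without comment before applying a localizing invariant. For a space or set $S$ we write $S\otimes\D=\colim_S\D$. When $S$ is a set, this is the direct sum of copies of $\D$. If $\Lambda$ is a set with a filter, ``for almost all $\nu$'' means for all $\nu$ in some member of the filter. The \emph{reduced product} $\rprod_\nu\D_\nu$ of categories or spectra is the colimit of the products over the members of the filter. The set $\N=\{1,2,\ldots\}$ always carries the cofinite filter.

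Fix $\Gamma$--sets $Z$ and $T$, and let $2^Z$ be the poset of subsets of $Z$. For $C\subset Z$, let $h_C\colon 2^Z\to\Sp$ be the functor with $h_C(B)=\bbS$ if $C\subset B$ and $h_C(B)=0$ otherwise. Then $\map(h_C,M)\simeq M(C)$, and hence
\begin{equation}\label{orth}
\map(h_C,h_{C'})=0\quad\text{unless } C'\subset C.
\end{equation}
We say that $M$ is \emph{built from} a collection of subsets of $Z$ if it lies in the stable subcategory generated by the corresponding $h_C$. Let $\mcR$ be the category of functors built from non-empty subsets. The group $\Gamma$ acts on $\mcR$.

\begin{lemma}\label{split}
Let $P\subset Z$, and let $N$ be built from a collection $\mathfrak A$. There is a cofiber sequence $N_P\to N\to N^P$ in which $N_P$ is built from the members of $\mathfrak A$ contained in $P$, and $N^P$ from the other members. Every map to $N$ from an object built from subsets of $P$ factors through $N_P$.
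\end{lemma}
\begin{proof}
By~\eqref{orth}, the mapping spectrum from an object built from subsets of $P$ to an object built from sets not contained in $P$ is zero. So the objects admitting such a sequence form a stable subcategory, which contains the generators. The last assertion follows from the same vanishing.
\end{proof}

For a relation $U$ on $Z$, put
$$U[C]=C\cup\{z:(z,c)\in U\text{ for some }c\in C\}.$$
Let $U_!$ be the left adjoint of $M\mapsto M\circ U[-]$, so that $U_!h_C=h_{U[C]}$. The inclusions $C\subset U[C]$ give a natural transformation $\eta_U\colon U_!\to\mathrm{id}$. More generally, an inequality between monotone self-maps of $2^Z$ induces a transformation between their left Kan extensions, compatibly with composition. Consequently:
\begin{itemize}
\item $\eta_{U'}$ factors through $\eta_U$ whenever $U\subset U'$;
\item $U_!U_!\to\mathrm{id}$ is the transformation associated to $U\cup(U\circ U)$;
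\item the two transformations $U_!\eta_U$ and $\eta_UU_!$ from $U_!U_!$ to $U_!$ are homotopic.
\end{itemize}

Now let $\Lambda$ be a set with a filter and the trivial $\Gamma$--action, and put $X=\Lambda\times T\times Z$. We view a subset $A\subset X$ as a family of subsets $A_{\nu,\alpha}\subset Z$, indexed by $(\nu,\alpha)\in\Lambda\times T$. A \emph{relation on $X$} will mean a family $U=(U_{\nu,\alpha})$ of symmetric relations on $Z$. Its support $\supp U\subset X$ is the set of points occurring in a pair of $U$. All operations are performed componentwise.

\begin{definition}
A \emph{control structure} on $X$ is a non-empty $\Gamma$--invariant set $\E$ of relations that is closed under subrelations, finite unions, and $U\mapsto U\circ U$. For a $\Gamma$--set $S$, let
$$\mcR(\E;S)\subset \rprod_{\nu}\Bigl(S\otimes\prod_T\mcR\Bigr)$$
be the full subcategory of families $M=(M_{\nu,s,\alpha})$ that are \emph{controlled} by some $U\in\E$. This means that each $M_{\nu,s,\alpha}$ is built from non-empty sets $C$ with $C\times C\subset U_{\nu,\alpha}$. We call $M$ \emph{torsion} if $\eta_U\colon U_!M\to M$ is null for some $U\in\E$.
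\end{definition}

Note that for each $\nu$ only finitely many $s\in S$ contribute to an object. If $M$ is controlled by $U'$, then $U_!M$ is controlled by the fourfold composite of $U\cup U'$. So the functors $U_!$ with $U\in\E$ act on $\mcR(\E;S)$.

\begin{lemma}\label{torsion}
The torsion objects form a thick subcategory of $\mcR(\E;S)$. It contains the cofiber of $\eta_U\colon U_!M\to M$ for all $M$ and all $U\in\E$.
\end{lemma}
\begin{proof}
Closure under shifts and retracts is clear. Let $N'\to N\to N''$ be a cofiber sequence with $\eta_U$ null on $N'$ and $N''$. Then $U_!N\to N$ lifts to $N'$, and by naturality the lift becomes null on $U_!U_!N$. Hence $N$ is torsion.

Let $Q$ be the cofiber of $U_!M\to M$. Since $\eta_UU_!\simeq U_!\eta_U$, the composite $U_!Q\to Q\to\Sigma U_!M$ agrees with the composite of two consecutive maps in the cofiber sequence
$$U_!Q\longrightarrow\Sigma U_!U_!M\xrightarrow{\Sigma U_!\eta_U}\Sigma U_!M.$$
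So $U_!Q\to Q$ lifts to $M$. By naturality $U_!U_!Q\to Q$ then factors through $U_!M\to M\to Q$, which is null.
\end{proof}

\begin{definition}
The Verdier quotient of $\mcR(\E;S)$ by the torsion objects is denoted $\D(\E;S)$.
\end{definition}

This category carries a $\Gamma$--action, and it is functorial in $S$ and for inclusions of control structures. By naturality, any map from $M$ to a torsion object becomes null on some $U_!M$. In particular, if $M'\to M$ has torsion cofiber, then some $\eta_U\colon U_!M\to M$ lifts to $M'$. The calculus of fractions therefore gives
\begin{equation}\label{homs}
\pi_0\map_{\D(\E;S)}(M,N)=\colim_{U\in\E}\pi_0\map_{\mcR(\E;S)}(U_!M,N).
\end{equation}

\section{Mayer--Vietoris sequences}\label{MV-sec}

Fix a family $\F$, a $\Gamma$--category $\C$, and a finitary localizing invariant $\bbE$ \emph{with values in spectra}. Other targets will be treated in Section~\ref{assembly-sec}. Put
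$$\Phi(\D)=\bbE\bigl((\C\otimes\D)_{h\Gamma}\bigr),\qquad \Omega=\coprod_{H\in\F}\Gamma/H.$$
Tensor products and homotopy orbits preserve colimits and fully faithful functors. (For the latter, recall that the mapping spectra between generators of $\D_{h\Gamma}$ are $\bigoplus_g\map(x,gy)$.) So $\Phi$ preserves filtered colimits and takes exact sequences of $\Gamma$--categories to cofiber sequences.

\begin{definition}
For a functor $\D(-)$ from $\Gamma$--sets to $\Gamma$--categories, let
$$W(\D(-))=\cofib\Bigl(\bigl|\Phi(\D(\Omega^{\bullet+1}))\bigr|\longrightarrow\Phi(\D(*))\Bigr).$$
We write $W(\E)=W(\D(\E;-))$ for a control structure $\E$, and $W(\mcP)=W(-\otimes\mcP)$ for a $\Gamma$--category $\mcP$.
\end{definition}

The realization of the \v Cech nerve $\Omega^{\bullet+1}$ is a model for $E_\F\Gamma$. Hence $W(\mcP)$ is the cofiber of the assembly map with coefficients $\C\otimes\mcP$. Since $W$ preserves filtered colimits, the projections induce a natural map
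\begin{equation}\label{compare}
W\bigl(\rprod_{k\in\N}\D_k(-)\bigr)\longrightarrow\rprod_{k\in\N}W(\D_k(-)).
\end{equation}
We will never need this map to be an equivalence. We use it together with the observation that, for any spectrum $W$, the diagonal $W\to\rprod_\N W$ is injective on homotopy groups.

For an invariant subset $A\subset X$, define a control structure
$$\E|A=\{U\in\E:\supp U\subset U'[A]\text{ for some }U'\in\E\}.$$

\begin{proposition}\label{MV}
Let $A_0,\ldots,A_m$ be invariant subsets of $X$. For non-empty $I\subset\{0,\ldots,m\}$, put $\E_I=\bigcap_{i\in I}\E|A_i$. Then
$$\colim_I W(\E_I)\longrightarrow W\bigl(\E|(A_0\cup\cdots\cup A_m)\bigr)$$
is an equivalence.
\end{proposition}
\begin{proof}
We omit $S$ from the notation. Let $\E'$ be a finite intersection of structures of the form $\E|A$. Given $U\in\E'$ and $U'\in\E$, let $U''$ consist of the pairs in $U'$ with an entry in $\supp U$. Then $U''\in\E'$, and $U'_!M\simeq U''_!M$ for every $M$ controlled by $U$. By~\eqref{homs}, the functor $\D(\E')\to\D(\E)$ is fully faithful. The same relation $U''$ shows that $\E'|B=\E'\cap\E|B$ for every invariant $B$.

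Consider first two subsets $A$ and $B$. We claim that
\begin{equation}\label{excision}
\D(\E|B)\big/\D(\E|A\cap\E|B)\longrightarrow\D(\E|(A\cup B))\big/\D(\E|A)
\end{equation}
is an equivalence. By Verdier's criterion, it is fully faithful provided that every morphism from $M\in\D(\E|A)$ to $N\in\D(\E|B)$ factors through $\D(\E|A\cap\E|B)$. After replacing $M$ by some $U_!M$, the morphism comes from $\mcR(\E)$. The components of $M$ are built from subsets of $P=U'[A]$ for some $U'\in\E$. By Lemma~\ref{split} the morphism factors through $N_P$, which lies in $\mcR(\E|A\cap\E|B)$.

For essential surjectivity, let $N$ be controlled by $U$, where $\supp U\subset U'[A\cup B]$, and again put $P=U'[A]$. Then $N_P\in\mcR(\E|A)$. The sets from which $N^P$ is built meet $U'[B]$, so they lie in $U[U'[B]]$. Hence $N^P\in\mcR(\E|B)$, and $N\to N^P$ is invertible in the target of~\eqref{excision}.

This proves the proposition for two subsets. In general, the colimit is the pushout of
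$$\colim_{I\not\ni m}W(\E_I)\longleftarrow\colim_{I\not\ni m}W(\E_I\cap\E|A_m)\longrightarrow W(\E|A_m).$$
Apply the induction hypothesis to $\E$ and to $\E|A_m$, and then the case of two subsets.
\end{proof}

The basic reason for $W(\E)$ to vanish is the following.

\begin{definition}
An equivariant map $\lambda\colon X\to\Omega$ is a \emph{labeling} of $\E$ if for every $U\in\E$ the following hold for almost all $\nu$.
\begin{enumerate}
\item We have $\lambda(\nu,\alpha,z)=\lambda(\nu,\alpha,z')$ for all $\alpha\in T$ and $(z,z')\in U_{\nu,\alpha}$.
\item The map $\lambda$ takes finitely many values on $\supp U\cap(\{\nu\}\times T\times Z)$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{label}
If $\E$ has a labeling, then $W(\E')=0$ for every control structure $\E'\subset\E$.
\end{lemma}
\begin{proof}
A labeling of $\E$ is also one of $\E'$, so we may take $\E'=\E$. Let $\mcR_\lambda(S)\subset\mcR(\E;\Omega\times S)$ be the full subcategory defined by the further requirement that the sets $C$ used to build $M_{\nu,(\omega,s),\alpha}$ carry the constant label $\omega$. By~\eqref{orth}, objects with different labels are orthogonal. So the functor $\mcR_\lambda(S)\to\mcR(\E;S)$ that sums over $\omega$ is fully faithful, and by (1) and (2) it is essentially surjective. It is equivariant and natural in $S$, and it reflects torsion objects.

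Its inverse gives a natural section of $\D(\E;\Omega\times S)\to\D(\E;S)$. Thus $W(\E)$ is a retract of $W(\D(\E;\Omega\times-))$. The latter vanishes because the augmented simplicial $\Gamma$--set $\Omega\times\Omega^{\bullet+1}\to\Omega$ has an extra degeneracy.
\end{proof}

\section{Metric properties of Lipschitz paths}\label{sparse-sec}

In this section and the next, $V$ is the vertex set of a graph whose closed balls of radius $1$ have at most $b$ elements, where $b\geqs2$. We write $d$ for the path metric, which may take the value $\infty$. A ball of radius $R$ has at most $b^R$ elements.

The Rips complex $P(V)$ is the set of probability measures on $V$ whose support has diameter at most $1$. We give it the metric induced by the $\ell^1$--norm, and put $d(v,\mu)=\sum_{x\in\supp\mu}\mu(x)d(v,x)$.

\begin{definition}
The \emph{path space} $Z(V)$ is the set of $1$--Lipschitz maps $\gamma\colon\R\to P(V)$. Its metric and its flow are
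$$d_Z(\gamma,\gamma')=\sup_t e^{-|t|}\|\gamma(t)-\gamma'(t)\|,\qquad(\phi_s\gamma)(t)=\gamma(t+s).$$
\end{definition}

The map $\phi_s$ is $e^{|s|}$--Lipschitz. If $\|\mu-\mu'\|<2$, then the supports of $\mu$ and $\mu'$ meet. Their union then has diameter at most $2$, so
\begin{equation}\label{lip}
|d(v,\mu)-d(v,\mu')|\leqs\|\mu-\mu'\|
\end{equation}
for $v$ in the same component. It follows that $t\mapsto d(v,\gamma(t))$ is $1$--Lipschitz, and that
\begin{equation}\label{speed}
d(x,x')\leqs|t-t'|+2\quad\text{for }x\in\supp\gamma(t),\ x'\in\supp\gamma(t').
\end{equation}

The goal of this section is the following result.

\begin{proposition}\label{sparse}
For every $\delta\in(0,1)$ there are an integer $L\geqs2$ and functions $w_v\colon Z(V)\to[0,1]$ $(v\in V)$, with a common Lipschitz constant, such that for all $\gamma\in Z(V)$:
\begin{enumerate}
\item $w_v(\gamma)=1$ for some $v$;
\item if $w_v(\gamma)>0$, then $d(v,\gamma(0))\leqs2L$;
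\item at most $\delta L$ vertices $v$ satisfy $w_v(\phi_t\gamma)>0$ for some $t\in[0,L]$.
\end{enumerate}
\end{proposition}

All constants will depend only on $b$ and $\delta$. Paths in different components are at distance $2$, so we may assume that $V$ is connected.

Put $\beta=4\log b$ and $c=8\beta e^{5\beta}$. First choose $\theta\in(0,1/4)$ with
\begin{equation}\label{theta}
6e^4b^{30}(c\theta)^\delta\leqs1.
\end{equation}
Then choose an integer $K$ so large that, with $L=K^2$,
\begin{equation}\label{K}
K\geqs12/\theta\qquad\text{and}\qquad6L^2e^{-K\theta^2/72}<1.
\end{equation}
In particular $3K/\theta+K\leqs L$. Define
$$f_v(\gamma)=\frac1K\int_0^Kd(v,\gamma(t))\,dt,\qquad
F_v(\gamma)=\min\Bigl\{3K,\ \inf_{s\in\R}\bigl(f_v(\phi_s\gamma)+\theta|s|\bigr)\Bigr\}.$$
The function $t\mapsto F_v(\phi_t\gamma)$ is $\theta$--Lipschitz. Only the values $|s|\leqs3K/\theta$ matter in the infimum, so $F_v(\gamma)$ depends only on $\gamma|_{[-L,L]}$.

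By a \emph{chain} we mean a sequence of vertices $x=(x_i)_{-L\leqs i<2L}$ with $d(x_i,x_{i+1})\leqs4$. We view $x$ as the step function $t\mapsto x_{\lfloor t\rfloor}$. The same formulas then define $f_v(\phi_sx)$ for $s\in[-L,2L-K]$ and $F_v(\phi_tx)$ for $t\in[0,L]$. The point of the next lemma is that chains give precision $\theta$, although their exponential growth rate does not depend on $\theta$.

\begin{lemma}\label{sample}
Let $\gamma\in Z(V)$, and let $A\subset V$ have at most $L$ elements. There is a chain $x$ such that for all $t\in[0,L]$,
$$|F_v(\phi_tx)-F_v(\phi_t\gamma)|\leqs\begin{cases}3&\text{for all }v\in V,\\ \theta&\text{for }v\in A.\end{cases}$$
\end{lemma}
\begin{proof}
Choose the $x_i$ independently, with $x_i$ distributed according to $\int_i^{i+1}\gamma(t)\,dt$. By~\eqref{speed}, $x$ is a chain and $|d(v,x_{\lfloor t\rfloor})-d(v,\gamma(t))|\leqs3$. So the error $f_v(\phi_sx)-f_v(\phi_s\gamma)$ is bounded by $3$, and it is $(6/K)$--Lipschitz in $s$.

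For an integer $s$, the error is the average of $K$ independent centered variables with values in $[-3,3]$. By Hoeffding's inequality~\cite{Hoeffding}, its absolute value exceeds $\theta/2$ with probability at most $2e^{-K\theta^2/72}$. There are at most $3L^2$ pairs $(v,s)$ with $v\in A$ and $s$ an integer in $[-L,2L-K]$. By~\eqref{K}, some outcome has error at most $\theta/2$ at all of them. It then has error at most $\theta$ for all $v\in A$ and all real $s$ in that interval. Both bounds pass from $f_v$ to $F_v$.
\end{proof}

A \emph{profile} is a sequence $p=(p_0,\ldots,p_L)$ in $\theta\bbZ\cap[0,2K]$ with $|p_{i+1}-p_i|\leqs\theta$. There are at most $L3^L\leqs6^L$ profiles. For a chain $x$ and a profile $p$, let $N(x)$ be the set of vertices within distance $3K$ of some $x_i$, and put
$$y_v=y_v(x,p)=\max_{0\leqs i\leqs L}\bigl(p_i-F_v(\phi_ix)\bigr).$$
Let $J=\lceil\delta L\rceil$. We call $\xi\in[0,K]^V$ \emph{bad for} $(x,p)$ if
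\begin{itemize}
\item $\xi_v>y_v-4$ for all $v\in N(x)$, and
\item $|\xi_v-y_v|<4\theta$ for at least $J$ vertices $v\in N(x)$.
\end{itemize}

\begin{lemma}\label{good}
Some $\xi\in[0,K]^V$ is bad for no pair $(x,p)$.
\end{lemma}
\begin{proof}
Put $\kappa=(e^{\beta K}-1)^{-1}\leqs b^{-3K}$. Choose the $\xi_v$ independently, with density $\kappa\beta e^{\beta u}$ on $[0,K]$. Fix $(x,p)$ and let $g_v=\Pr(\xi_v\leqs y_v-4)$. We claim that
$$\Pr(|\xi_v-y_v|<4\theta)\leqs c\theta(g_v+\kappa).$$
If $y_v>K+1$, the left side is zero. Otherwise $g_v+\kappa\geqs\kappa e^{\beta(y_v-4)}$, while the left side is at most $8\theta\kappa\beta e^{\beta(y_v+1)}$. This proves the claim. Since $|N(x)|\leqs3Lb^{3K}$, the probability that $\xi$ is bad for $(x,p)$ is at most
$$(c\theta)^J\sum_{\substack{A\subset N(x)\\|A|=J}}\ \prod_{v\in A}(g_v+\kappa)\prod_{v\in N(x)\setminus A}(1-g_v)
\leqs(c\theta)^J(1+\kappa)^{|N(x)|}\leqs(c\theta)^{\delta L}e^{3L}.$$

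For $u\in V$, let $\mathcal B_u$ be the event that $\xi$ is bad for some $(x,p)$ with $x_0=u$. There are at most $b^{12L}$ such chains. By~\eqref{theta},
$$\Pr(\mathcal B_u)\leqs\bigl(6e^3b^{12}(c\theta)^\delta\bigr)^L\leqs e^{-1}b^{-18L}.$$
The event $\mathcal B_u$ involves only the variables $\xi_v$ with $d(u,v)\leqs8L+3K\leqs9L$. So it shares variables with at most $b^{18L}$ of these events, counting itself.

The Lov\'asz local lemma~\cite[Corollary 5.1.2]{AS} states that finitely many events of probability at most $q$ can be avoided simultaneously if each is mutually independent of all but at most $D$ of the others and $eq(D+1)\leqs1$. Hence no finite collection of the $\mathcal B_u$ covers $[0,K]^V$. These sets are open and $[0,K]^V$ is compact, so the whole collection does not cover it either.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{sparse}]
Take $\xi$ as in Lemma~\ref{good}, and set
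$$G(\gamma)=\inf_v\bigl(F_v(\gamma)+\xi_v\bigr),\qquad
w_v(\gamma)=\max\Bigl\{0,\ 1-\frac{F_v(\gamma)+\xi_v-G(\gamma)}{\theta}\Bigr\}.$$
A vertex in $\supp\gamma(0)$ has $F_v(\gamma)\leqs K$, so $0\leqs G\leqs2K$. If $F_v(\gamma)<3K$, then $d(v,\gamma(t))<3K$ for some $|t|\leqs L$, and so $d(v,\gamma(0))\leqs2L$. This gives (2). It also shows that the infimum defining $G$ is attained, which gives (1). If $d_Z(\gamma,\gamma')\leqs e^{-L}$, then~\eqref{lip} yields $|F_v(\gamma)-F_v(\gamma')|\leqs e^Ld_Z(\gamma,\gamma')$ for all $v$. Hence each $w_v$ is $(2e^L/\theta)$--Lipschitz.

Suppose that (3) fails for $\gamma$, and let $A$ consist of $J$ of the vertices in question. Choose $x$ by Lemma~\ref{sample}. Since $t\mapsto G(\phi_t\gamma)$ is $\theta$--Lipschitz, the numbers $p_i=\theta\lfloor G(\phi_i\gamma)/\theta\rfloor$ form a profile. For all $v$ and $i$ we have $\xi_v\geqs p_i-F_v(\phi_i\gamma)$. Therefore $\xi_v\geqs y_v-3$ for all $v$, and $\xi_v\geqs y_v-\theta$ for $v\in A$.

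Given $v\in A$, choose $t\in[0,L]$ with $w_v(\phi_t\gamma)>0$, and let $i$ be an integer nearest to $t$. Then
\begin{align*}
\xi_v&<G(\phi_t\gamma)-F_v(\phi_t\gamma)+\theta\leqs G(\phi_i\gamma)-F_v(\phi_i\gamma)+2\theta\\
&\leqs p_i-F_v(\phi_ix)+4\theta\leqs y_v+4\theta.
\end{align*}
Moreover $F_v(\phi_tx)\leqs2K+2\theta<3K$, so $v\in N(x)$. Thus $\xi$ is bad for $(x,p)$, a contradiction.
\end{proof}

\section{Decompositions of the path space}\label{decomp-sec}

We now turn Proposition~\ref{sparse} into a decomposition of $Z(V)$ at two scales.

\begin{definition}
A path $\gamma'$ is \emph{$(r,\eps)$--close} to $\gamma$ if $d_Z(\gamma',\phi_s\gamma)\leqs\eps$ for some $|s|\leqs r$. An \emph{anchor} is a map $a\colon Z(V)\to V$ with $\sup_\gamma d(a(\gamma),\gamma(0))<\infty$. A subset $A\subset Z(V)$ is \emph{$r$--anchored} if there are an anchor $a$ and $\eps>0$ such that $a(\gamma')=a(\gamma)$ whenever $\gamma\in A$ and $\gamma'$ is $(r,\eps)$--close to $\gamma$.
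\end{definition}

\begin{theorem}\label{decomp}
Let $m=2b^4$. For every $r\geqs1$ there exists $N$ such that, for every $r'\geqs1$, the space $Z(V)$ is the union of $m$ sets that are $r$--anchored and $N$ sets that are $r'$--anchored.
\end{theorem}

It will be essential that $m$ does not depend on $r$, and that $N$ does not depend on $r'$. We need two lemmas.

\begin{lemma}\label{color}
Let $a$ be an anchor, $\rho\in\N$, and $\eps>0$. Suppose that $d(a(\gamma'),a(\gamma))\leqs\rho$ whenever $\gamma\in A$ and $\gamma'$ is $(r,\eps)$--close to $\gamma$. Then $A$ is a union of $b^{2\rho}$ sets that are $r$--anchored.
\end{lemma}
\begin{proof}
Color $V$ greedily with $b^{2\rho}$ colors, so that distinct vertices of the same color are more than $2\rho$ apart. Let $a_j(\gamma)$ be the unique vertex of color $j$ within $\rho$ of $a(\gamma)$ if there is one, and $a(\gamma)$ otherwise. Then $a_j$ shows that $\{\gamma\in A:a(\gamma)\text{ has color }j\}$ is $r$--anchored.
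\end{proof}

For a function $u\colon Z(V)\to[0,1]$, define the \emph{age}
$$\tau_u(\gamma)=-\log\,\sup_{s\geqs0}e^{-s}u(\phi_{-s}\gamma)\in[0,\infty].$$
This is a continuous substitute for the time elapsed since $u$ was last non-zero.

\begin{lemma}\label{age}
\mbox{}
\begin{enumerate}
\item If $u(\phi_{-s}\gamma)=1$ and $s\geqs0$, then $\tau_u(\gamma)\leqs s$.
\item If $u(\phi_s\gamma)=0$ for all $s\in[0,t]$, then $\tau_u(\phi_t\gamma)=\tau_u(\gamma)+t$.
\item If $u$ is $C$--Lipschitz, then $\min\{\tau_u,D\}$ is $Ce^D$--Lipschitz.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two statements are immediate. For the third, each function $e^{-s}u\circ\phi_{-s}$ is $C$--Lipschitz, and hence so is the supremum.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{decomp}]
Apply Proposition~\ref{sparse} with $\delta=1/(56r)$, and put $N=b^{16L+6}$. Parts (1) and (3) of that proposition force $\delta L\geqs1$. Now fix $r'$. For a function $u$ on $Z(V)$, write $u^{[R]}=\max_{|s|\leqs R}u\circ\phi_s$ and $u_+=\max\{u,0\}$.

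\smallskip
\emph{Slow paths.} Let $B$ be the set of $\gamma$ for which some vertex $v$ satisfies $d(v,\gamma(t))\leqs4L$ for all $|t|\leqs r'$. For every path choose $a(\gamma)\in\supp\gamma(0)$. If $\gamma\in B$ and $\gamma'$ is $(r',1)$--close to $\gamma$, then $d(a(\gamma'),a(\gamma))\leqs8L+3$ by~\eqref{lip}. By Lemma~\ref{color}, $B$ is a union of $N$ sets that are $r'$--anchored.

\smallskip
\emph{Markers.} For each vertex $v$, put
$$u_v=\bigl(1-2w_v^{[2L]}\bigr)_+,\qquad k_v=\bigl(2w_v^{[L]}-1\bigr)_+.$$
Let $\psi(y)=\max_j(1-|y-jL|)_+$, where $j$ runs over the integers with $0\leqs jL\leqs2r'+L$, and let $\psi(\infty)=0$. The function
$$u=\sup_v\ k_v\cdot(\psi\circ\tau_{u_v})$$
is Lipschitz by Lemma~\ref{age}(3). We claim that it has two properties.
\begin{itemize}
\item[(a)] Every orbit segment of length $L$ contains a segment of length $4r$ on which $u=0$.
\item[(b)] If $\gamma\notin B$, then $u(\phi_t\gamma)=1$ for some $t\in[r',r'+L]$.
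\end{itemize}

Consider an orbit segment of length $L$. At most $3\delta L$ of the functions $k_v$ are non-zero somewhere on it. For such a vertex, $u_v$ vanishes on the whole segment, so $\tau_{u_v}$ is infinite there or increases at unit speed. Thus $\psi\circ\tau_{u_v}$ vanishes outside two open intervals of length $2$. Removing all these intervals leaves at most $6\delta L+1\leqs7\delta L$ segments, of total length at least $L-12\delta L\geqs L/2$. One of them has length at least $1/(14\delta)=4r$. This proves (a).

For (b), choose $v$ with $w_v(\phi_{r'}\gamma)=1$. Since $\gamma\notin B$, there is $t_0\in[-r',r']$ with $d(v,\gamma(t_0))>4L$. By Proposition~\ref{sparse}(2), $u_v(\phi_{t_0}\gamma)=1$, and hence $\tau_{u_v}(\phi_{r'}\gamma)\leqs2r'$. For $t\in[r',r'+L]$ we have $k_v(\phi_t\gamma)=1$ and $u_v(\phi_t\gamma)=0$. So in this interval $\tau_{u_v}$ passes through a multiple of $L$ that is at most $2r'+L$, and at that time $u=1$.

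\smallskip
\emph{Moving paths.} Put $u_1=(2u-1)_+$ and $u_2=(1-2u^{[2r]})_+$. On any orbit segment of length $2r$, one of these two functions vanishes identically. Let $t_1=r'+L+r$. The complement of $B$ is then covered by the two sets
$$A_j=\{\gamma\notin B: u_j(\phi_t\gamma)=0\text{ whenever }|t-t_1|\leqs r\},\qquad j=1,2.$$
Define bounded Lipschitz functions on $Z(V)$ by
$$\vartheta_j(\gamma)=t_1-\min\{\tau_{u_j}(\phi_{t_1}\gamma),\,L+2r\}.$$

Let $\gamma\in A_j$ and $|s|\leqs r$. By (a) and (b), $u_j(\phi_t\gamma)=1$ for some $t\in[r',r'+L]$. So $\tau_{u_j}(\phi_{t_1+s}\gamma)\leqs L+2r$, and Lemma~\ref{age}(2) gives $\vartheta_j(\phi_s\gamma)=\vartheta_j(\gamma)-s$. Hence the Lipschitz map
$$Z(V)\longrightarrow P(V),\qquad\gamma\longmapsto\gamma(\vartheta_j(\gamma))$$
takes the same value at $\gamma$ and at $\phi_s\gamma$. Choosing a vertex in the support of $\gamma(\vartheta_j(\gamma))$ defines an anchor. For small $\eps$, it satisfies the hypothesis of Lemma~\ref{color} for $A_j$ with $\rho=2$. So $A_1\cup A_2$ is a union of $2b^4$ sets that are $r$--anchored.
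\end{proof}

\section{A vanishing theorem for the path space}\label{vanishing-sec}

We now combine Sections~\ref{MV-sec} and~\ref{decomp-sec}. Let $T$ be a $\Gamma$--set with stabilizers in $\F$, and let $\Theta\subset\Gamma$ be a finite symmetric set containing the identity. It need not generate $\Gamma$. We make $\Gamma$ and $T$ into graphs of bounded degree by joining $g$ to $gh$, and $\alpha$ to $h\alpha$, for $h\in\Theta$. Put
$$Y=P(\Gamma),\qquad Z=Z(\Gamma),\qquad X=\N\times T\times Z.$$

\begin{definition}
A relation $U$ on $X$ has \emph{size at most $r$} if the following hold for every $n\in\N$.
\begin{enumerate}
\item If $(\gamma,\gamma')\in U_{n,\alpha}$, then $\gamma'$ is $(r,r/n)$--close to $\gamma$.
\item Some finite subcomplex of $Y$ contains $\gamma(0)$ for all $\alpha\in T$ and all $\gamma\in\supp U_{n,\alpha}$.
\end{enumerate}
From now on, $\E$ denotes the set of relations of finite size.
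\end{definition}

If $U$ has size at most $r$, then $U\circ U$ has size at most $r(1+e^r)$. So $\E$ is a control structure.

\begin{theorem}\label{vanishing}
We have $W(\E)=0$.
\end{theorem}

We deduce this from the next proposition. Here $m$ is the constant of Theorem~\ref{decomp} for the graph $T$.

\begin{proposition}\label{pieces}
For every $k\in\N$ there are invariant subsets $A^k_0,\ldots,A^k_m$ covering $X$, and control structures $\E^k_0,\ldots,\E^k_m\subset\E$, with the following properties.
\begin{enumerate}
\item If $U$ and $U'$ have size at most $k/2$ and $\supp U\subset U'[A^k_j]$, then $U\in\E^k_j$.
\item For every non-empty $I$, the structure $\E^k_I=\bigcap_{j\in I}\E^k_j$ satisfies $W(\E^k_I)=0$.
\end{enumerate}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{vanishing} assuming Proposition~\ref{pieces}]
Give $\Lambda=\N\times\N$ the filter generated by the sets $\{(k,n):k\geqs k_0,\ n\geqs n_0(k)\}$. Let $\G$ be the control structure on $\Lambda\times T\times Z=\N\times X$ consisting of the sequences $(U^k)_k$ in $\E$ whose sizes are bounded independently of $k$. The sets $A_j=\coprod_kA^k_j$ cover $\N\times X$. Put $\G_I=\bigcap_{j\in I}\G|A_j$.

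Repeating an object for every $k$, and regrouping a doubly indexed family according to $k$, give functors
$$\D(\E;S)\longrightarrow\D(\G;S)\longrightarrow\rprod_k\D(\E;S)$$
whose composite is the diagonal. If $(U^k)_k\in\G_I$, then $U^k\in\E^k_I$ for almost all $k$, by (1). So regrouping also gives functors $\D(\G_I;S)\to\rprod_k\D(\E^k_I;S)$, natural in $I$ and $S$. Using~\eqref{compare}, we obtain a commutative diagram
$$\xymatrix{
&\colim\limits_IW(\G_I)\ar[r]\ar[d]_{\simeq}&\colim\limits_I\rprod_kW(\E^k_I)\ar[d]\\
W(\E)\ar[r]&W(\G)\ar[r]&\rprod_kW(\E).}$$
The left vertical map is an equivalence by Proposition~\ref{MV}, and the upper right corner vanishes by (2). So the bottom composite is null. It is the diagonal, which is injective on homotopy groups. Hence $W(\E)=0$.
\end{proof}

To prove Proposition~\ref{pieces}, we pull back the decompositions of $Z(T)$. For $\alpha\in T$, the map $q_\alpha\colon\Gamma\to T$, $g\mapsto g^{-1}\alpha$, does not increase distances. Pushing measures forward gives a $1$--Lipschitz map $q_\alpha\colon Z\to Z(T)$ that commutes with the flows. It satisfies $q_{g\alpha}(g\gamma)=q_\alpha(\gamma)$. Thus any subset of $Z(T)$ pulls back to an \emph{invariant} subset of $T\times Z$. This is why no symmetry was required in Sections~\ref{sparse-sec} and~\ref{decomp-sec}.

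\begin{lemma}\label{lift}
Let $A\subset Z(T)$ be $r$--anchored. There are $\eps>0$ and an equivariant map $\lambda\colon T\times Z\to\Omega$ such that:
\begin{enumerate}
\item $\lambda(\alpha,\gamma')=\lambda(\alpha,\gamma)$ whenever $q_\alpha\gamma\in A$ and $\gamma'$ is $(r,\eps)$--close to $\gamma$;
\item for each finite subcomplex $Y_0\subset Y$, the map $\lambda$ takes finitely many values on $T\times\{\gamma:\gamma(0)\in Y_0\}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Choose an anchor $a$ and $\eps\leqs1$ as in the definition, and let $D$ bound the distance from $a(\gamma)$ to $\gamma(0)$ on $Z(T)$. For $x\in T$, let $H_x$ be the subgroup generated by the elements that fix $x$ and have $\Theta$--length at most $2D+r+3$. These subgroups lie in $\F$, and there are only finitely many of them.

Given $(\alpha,\gamma)$, put $x=a(q_\alpha\gamma)$. Edge paths lift along $q_\alpha$, so some $g\in\Gamma$ within distance $D$ of $\supp\gamma(0)$ satisfies $g^{-1}\alpha=x$. Define
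$$\lambda(\alpha,\gamma)=gH_x\in\Gamma/H_x\subset\Omega.$$
Let $g'$ be such an element for $(\alpha,\gamma')$, where either $\gamma'=\gamma$ or $\gamma$ and $\gamma'$ are as in (1). In both cases the vertex $x$ is the same. So $g^{-1}g'$ fixes $x$, and by~\eqref{speed} it has length at most $2D+r+3$. Thus $gH_x=g'H_x$. This shows that $\lambda$ is well defined and proves (1). Equivariance and (2) follow from the formula.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pieces}]
Apply Theorem~\ref{decomp} to $T$ with $r=k$, obtaining $N$. For each $l\in\N$ we get a cover of $Z(T)$ by $k$--anchored sets $A_{1,l},\ldots,A_{m,l}$ and $l$--anchored sets $B_{1,l},\ldots,B_{N,l}$. Apply Lemma~\ref{lift} to these $m+N$ sets, and let $\eps_l$ be the smallest of the resulting constants. Choose $l(n)\to\infty$ so slowly that $n\eps_{l(n)}\to\infty$. For $1\leqs j\leqs m$ and $1\leqs i\leqs N$, put
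$$A^k_j=\{(n,\alpha,\gamma):q_\alpha\gamma\in A_{j,l(n)}\},\qquad B_i=\{(n,\alpha,\gamma):q_\alpha\gamma\in B_{i,l(n)}\},$$
and let $A^k_0=\bigcup_iB_i$. The maps from Lemma~\ref{lift} combine to give equivariant maps $\lambda_j,\lambda'_i\colon X\to\Omega$.

Let $\E^k_0=\E|A^k_0$. For $j\geqs1$, let $\E^k_j$ consist of those $U\in\E$ such that, for almost all $n$, the map $\lambda_j$ is constant on every pair of every $U_{n,\alpha}$. By Lemma~\ref{lift}(2), $\lambda_j$ is a labeling of $\E^k_j$.

Suppose that $U$ and $U'$ have size at most $r$, and that $\supp U\subset U'[A]$. Then both members of any pair in $U_{n,\alpha}$ are $(2r,r(1+e^r)/n)$--close to a single path in $A_{n,\alpha}$. For almost all $n$ we have $r(1+e^r)/n\leqs\eps_{l(n)}$ and $2r\leqs l(n)$. Taking $A=A^k_j$ and $r=k/2$ proves (1) for $j\geqs1$, while for $j=0$ it holds by definition. Taking $A=B_i$ and $r$ arbitrary shows that $\lambda'_i$ is a labeling of $\E|B_i$.

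If $I$ contains some $j\geqs1$, then $W(\E^k_I)=0$ by Lemma~\ref{label}. Finally, Proposition~\ref{MV} expresses $W(\E^k_0)$ as a colimit of values of $W$ on intersections of the structures $\E|B_i$. These values also vanish by Lemma~\ref{label}.
\end{proof}

\section{Assembly}\label{assembly-sec}

In this section we construct the transfer and prove the results stated in the introduction. We keep the notation of Section~\ref{vanishing-sec}, and put $\mcP=\prod_T\Sp^\omega$.

Evaluation at $Z\in2^Z$ is an equivariant exact functor $\mcR\to\Sp^\omega$. It inverts every $\eta_U$, so it kills torsion objects. We obtain a functor that forgets control,
$$\mathrm{ev}\colon\D(\E;S)\longrightarrow\rprod_n(S\otimes\mcP).$$

\begin{proposition}\label{transfer}
There is an equivariant exact functor $S\otimes Y\otimes\mcP\to\D(\E;S)$, natural in $S$, whose composite with $\mathrm{ev}$ is the projection to $S\otimes\mcP$ followed by the diagonal.
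\end{proposition}
\begin{proof}
Let $Z^n$ be the space of sequences $(y_i)_{|i|\leqs n^2}$ in $Y$ such that $y_i$ and $y_{i+1}$ lie in a common simplex and $\|y_{i+1}-y_i\|\leqs1/n$. We regard $Z^n$ as a subset of $Z$ by setting $\gamma(i/n)=y_i$, interpolating linearly, and extending by constants outside $[-n,n]$. For a closed simplex $\sigma$ of $Y$, let $Z^n_\sigma$ consist of the sequences whose first term lies in $\sigma$. Shrinking a sequence towards its first term, one step at a time, deforms $Z^n_\sigma$ onto $\sigma$. So $Z^n_\sigma$ is contractible.

Each choice of the common simplices defines a convex polytope in $Z^n$. Two such polytopes meet in a face of both, cut out by the vanishing of some coordinates. Thus $Z^n$ is a polyhedral complex with finitely many $\Gamma$--orbits of cells, and each $Z^n_\sigma$ is a finite subcomplex. After repeated barycentric subdivision, all cells have $d_Z$--diameter at most $1/n$.

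For $B\subset Z$, let $Z^n_\sigma(B)$ be the union of the closed cells of $Z^n_\sigma$ contained in $B$, and set
$$M^n_\sigma(B)=\Sigma^\infty_+Z^n_\sigma(B).$$
Attaching a cell $C$ changes this functor by a map with cofiber $\Sigma^{\dim C}h_C$. So $M^n_\sigma$ is built from the closed cells of $Z^n_\sigma$. Writing $\mathrm{Face}(Y)$ for the poset of simplices, we obtain an equivariant functor
\begin{equation}\label{tr}
\mathrm{Face}(Y)\times(S\otimes\mcP)\longrightarrow\mcR(\E;S),\qquad(\sigma,P)\longmapsto(P_{s,\alpha}\otimes M^n_\sigma)_{n,s,\alpha}.
\end{equation}
It is exact in $P$ and natural in $S$. We claim that it takes each inclusion $\sigma\subset\sigma'$ to a map with torsion cofiber.

Choose a vertex $x$ of $\sigma$. Define $\mathrm{sh}\colon Z^n_{\sigma'}\to Z^n_{\sigma'}$ by dropping the last term of a sequence and inserting a new first term. The new term is obtained by moving the old first term $y$ straight towards $x$, through the distance $\min\{1/n,\|y-x\|\}$. Since $\sigma'$ has diameter at most $2$, the iterate $\mathrm{sh}^{2n}$ has image in $Z^n_\sigma$.

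There is a homotopy from the identity to $\mathrm{sh}$: starting at the last term, slide each term in turn linearly to its predecessor, and finally slide the first term to its new value. This homotopy stays in $Z^n_{\sigma'}$, preserves $Z^n_\sigma$, and moves paths by at most $1/n$. By concatenation we get a homotopy $H$ from the identity to $\mathrm{sh}^{2n}$. For $j\leqs2n$, the paths $\mathrm{sh}^j\gamma$ and $\phi_{-j/n}\gamma$ agree on $[2-n,n]$. So every point of the track of $\gamma$ under $H$ is $(2,1/n+2e^{2-n})$--close to $\gamma$.

Let $U_n$ be the smallest symmetric relation that relates each $\gamma\in Z^n_{\sigma'}$ to all points of the cells of $Z^n_{\sigma'}$ meeting its track. By the last estimate, $U_{n,\alpha}=U_n$ defines an element $U\in\E$. Naturally in $B$, the homotopy $H$ deforms the inclusion of pairs
$$\bigl(Z^n_{\sigma'}(B),Z^n_\sigma(B)\bigr)\longrightarrow\bigl(Z^n_{\sigma'}(U_n[B]),Z^n_\sigma(U_n[B])\bigr)$$
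to a map into the subspace. So for $Q^n=\cofib(M^n_\sigma\to M^n_{\sigma'})$, the map $Q^n\to Q^n\circ U_n[-]$ is null. Its adjoint is $\eta_{U_n}$, and the claim follows.

After passing to $\D(\E;S)$, the functor~\eqref{tr} therefore inverts all morphisms of $\mathrm{Face}(Y)$. The realization of this poset is $Y$, so we obtain a functor on $S\otimes Y\otimes\mcP$. The natural equivariant equivalences $M^n_\sigma(Z)=\Sigma^\infty_+Z^n_\sigma\to\bbS$ identify its composite with $\mathrm{ev}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{iso}]
Assume first that $\bbE$ takes values in spectra. By Proposition~\ref{transfer} and~\eqref{compare}, the composite
$$W(Y\otimes\mcP)\longrightarrow W(\mcP)\longrightarrow\rprod_nW(\mcP)$$
factors through $W(\E)$, which vanishes by Theorem~\ref{vanishing}. So the first map is zero on homotopy groups. As $\Theta$ grows, the complexes $Y$ exhaust the full simplex on $\Gamma$, which is contractible. Hence $\colim_\Theta Y\otimes\mcP\to\mcP$ is an equivalence of $\Gamma$--categories. Since $W$ preserves filtered colimits, $W(\mcP)=0$. This is the assertion for $\C\otimes\mcP$.

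An arbitrary $\bbE$ is the composite of the universal finitary localizing invariant $\mathcal U$ with a colimit-preserving functor~\cite{BGT}, so it suffices to treat $\mathcal U$. By Efimov's rigidity theorem~\cite{Efimov}, the target of $\mathcal U$ is dualizable. That is, it is a retract, through colimit-preserving functors, of a compactly generated stable category. An object of it therefore vanishes if every colimit-preserving functor to spectra kills it. The composite of such a functor with $\mathcal U$ is a spectrum-valued finitary localizing invariant, so the first case applies. (This is our only use of~\cite{Efimov}.)

Finally, $\mcP$ acts componentwise on $\prod_T\C$. This makes $\prod_T\C$ an equivariant retract of $(\prod_T\C)\otimes\mcP$, which gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Take $T=\Omega$. We work in the stable category of functors $\Psi$ from $\Gamma$--categories to $\M$. Using the diagonal $\Sp^\omega\to\mcP$, define
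$$(\bbJ\Psi)(\C)=\fib\bigl(\Psi(\C)\to\Psi(\C\otimes\mcP)\bigr).$$
Then $\bbJ$ is an exact functor with a natural transformation $\iota\colon\bbJ\to\mathrm{id}$. We write $\iota^i\colon\bbJ^i\to\mathrm{id}$ for its iterates. For a $\Gamma$--CW complex $B$, let $H_B$ be the functor $\C\mapsto H^\Gamma(B;\bbE_\C)$.

A $\Gamma$--set $S$ with stabilizers in $\F$ admits an equivariant map $\pi\colon S\to T$. Evaluating at $\pi(s)$ in the summand indexed by $s$ gives an equivariant retraction $S\otimes\mcP\to S\otimes\Sp^\omega$. Since $H_S(\C)=\bbE((S\otimes\C)_{h\Gamma})$, it follows that $\iota$ is null on $H_S$.

Let $B$ be a model for $E_\F\Gamma$ of dimension $n$, with skeleta $B^i$. There are cofiber sequences
$$H_{B^{i-1}}\longrightarrow H_{B^i}\longrightarrow\Sigma^iH_{S_i},$$
where $S_i$ is the $\Gamma$--set of $i$--cells. So $\iota\colon\bbJ H_{B^i}\to H_{B^i}$ lifts to $H_{B^{i-1}}$. By naturality and induction, $\iota^{i+1}$ is null on $H_{B^i}$. In particular $\iota^{n+1}$ is null on $H_B$.

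Let $\Psi$ be the cofiber of the assembly map $H_B\to H_{\mathrm{pt}}$, and let $\partial\colon\Psi\to\Sigma H_B$ be the boundary map. Theorem~\ref{iso} says that $\iota\colon\bbJ\Psi\to\Psi$ is an equivalence, and hence so is $\iota^{n+1}\colon\bbJ^{n+1}\Psi\to\Psi$. Since
$$\partial\circ\iota^{n+1}\simeq\iota^{n+1}\circ\bbJ^{n+1}\partial\simeq0,$$
the map $\partial$ is null. Therefore $H_B\to H_{\mathrm{pt}}$ has a left inverse as a map of functors.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
In (1), the barycentric subdivision is a finite-dimensional $\Gamma$--CW complex. Its non-empty fixed sets are convex, hence contractible, so it is a model for $E_\F\Gamma$. For (3), take $\F$ trivial and $\bbE=\bbK$, and let $\C$ be the category of perfect $R$--modules with the trivial action. Then $\C_{h\Gamma}$ is the category of perfect $R[\Gamma]$--modules. Part (2) is the same statement at the level of spectra, with $R=\bbS$ and $\Gamma=\pi_1B$.
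\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} N.~Alon and J.~H. Spencer. \emph{The probabilistic method}. Second edition, Wiley, 2000.

\bibitem{Bartels} A.~Bartels. Squeezing and higher algebraic $K$-theory. \emph{$K$-Theory}, 28:19--37, 2003.

\bibitem{BL} A.~Bartels and W.~L\"uck. Geodesic flow for CAT(0)-groups. \emph{Geom. Topol.}, 16:1345--1391, 2012.

\bibitem{BCG} G.~Besson, G.~Courtois, and S.~Gallot. Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative. \emph{Geom. Funct. Anal.}, 5:731--799, 1995.

\bibitem{BGT} A.~J. Blumberg, D.~Gepner, and G.~Tabuada. A universal characterization of higher algebraic $K$-theory. \emph{Geom. Topol.}, 17:733--838, 2013.

\bibitem{BCKW} U.~Bunke, D.-C. Cisinski, D.~Kasprowski, and C.~Winges. Controlled objects in left-exact $\infty$-categories and the Novikov conjecture. arXiv:1911.02338.

\bibitem{BD} U.~Bunke and B.~D\"unzinger. Motivic Dirac and dual Dirac maps for groups acting on trees. arXiv:2612.41047.

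\bibitem{BEKW} U.~Bunke, A.~Engel, D.~Kasprowski, and C.~Winges. Injectivity results for coarse homology theories. \emph{Proc. Lond. Math. Soc.}, 121:1619--1684, 2020.

\bibitem{BKW-A} U.~Bunke, D.~Kasprowski, and C.~Winges. Split injectivity of A-theoretic assembly maps. arXiv:1811.11864.

\bibitem{BKW} U.~Bunke, D.~Kasprowski, and C.~Winges. On the Farrell--Jones conjecture for localising invariants. arXiv:2111.02490.

\bibitem{CG} G.~Carlsson and B.~Goldfarb. The integral $K$-theoretic Novikov conjecture for groups with finite asymptotic dimension. \emph{Invent. Math.}, 157:405--418, 2004.

\bibitem{CP} G.~Carlsson and E.~K. Pedersen. Controlled algebra and the Novikov conjectures for $K$- and $L$-theory. \emph{Topology}, 34:731--758, 1995.

\bibitem{DL} J.~F. Davis and W.~L\"uck. Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory. \emph{$K$-Theory}, 15:201--252, 1998.

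\bibitem{Efimov} A.~I. Efimov. Rigidity of the category of localizing motives. arXiv:2510.17010.

\bibitem{FJ} F.~T. Farrell and L.~E. Jones. $K$-theory and dynamics. I. \emph{Ann. of Math.}, 124:531--569, 1986.

\bibitem{GTY} E.~Guentner, R.~Tessera, and G.~Yu. A notion of geometric complexity and its application to topological rigidity. \emph{Invent. Math.}, 189:315--357, 2012.

\bibitem{Hoeffding} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem{Kas} D.~Kasprowski. On the $K$-theory of groups with finite decomposition complexity. \emph{Proc. Lond. Math. Soc.}, 110:565--592, 2015.

\bibitem{Lind} E.~Lindenstrauss. Mean dimension, small entropy factors and an embedding theorem. \emph{Publ. Math. Inst. Hautes \'Etudes Sci.}, 89:227--262, 1999.

\bibitem{MNN} A.~Mathew, N.~Naumann, and J.~Noel. Nilpotence and descent in equivariant stable homotopy theory. \emph{Adv. Math.}, 305:994--1084, 2017.

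\bibitem{MPX} G.~L. Miller, R.~Peng, and S.~C. Xu. Parallel graph decompositions using random shifts. In \emph{Proceedings of the 25th ACM Symposium on Parallelism in Algorithms and Architectures}, pages 196--203, 2013.

\bibitem{OAI} OpenAI. The Bass trace conjecture and the characteristic-zero Kaplansky idempotent conjecture. Preprint, \url{github.com/openai/math}, 2026.

\bibitem{Pisier} G.~Pisier. Remarques sur un r\'esultat non publi\'e de B.~Maurey. \emph{S\'eminaire d'Analyse Fonctionnelle} 1980--1981, Exp.~V, \'Ecole Polytechnique.

\bibitem{RTY} D.~A. Ramras, R.~Tessera, and G.~Yu. Finite decomposition complexity and the integral Novikov conjecture for higher algebraic $K$-theory. \emph{J. Reine Angew. Math.}, 694:129--178, 2014. arXiv:1111.7022.

\end{thebibliography}

\end{document}
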